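\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Eis}{Eis}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}\newcommand{\F}{\mathbb F}\newcommand{\eps}{\varepsilon}
\newcommand{\cW}{\mathcal W}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Conductor dropping in horizontal aspects]{Subconvex bounds for $\GL_n$ with conductor dropping in horizontal aspects}
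\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a subconvex bound, in terms of the full analytic conductor, for every standard $L$-function on $\GL_n/\Q$ whose primes with trivial Euler factor have product at least a fixed, arbitrarily small, power of the conductor. No condition is imposed at the other places.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}
Let $\pi$ be a unitary cuspidal automorphic representation of $\GL_n$ over $\Q$, with analytic conductor $C(\pi)$. The subconvexity problem asks for a power saving over the bound $L(\frac12,\pi)\ll C(\pi)^{1/4+\eps}$. It is solved for $n\le2$ \cite{MV}. In general rank, the available results \cite{N1,N2,Ma,HN} concern families that vary at one place, and they require all the parameters at that place to have the same size. When this requirement fails, one says that the \emph{conductor drops}.

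This paper removes both restrictions when $\pi$ has a small amount of total ramification. The ramified primes may vary, so the result is \emph{horizontal} in the sense of Hu and Nelson \cite{HN}.

\subsection{Motivating goals: prime twists and conductor dropping}
Hu and Nelson proved subconvexity on definite $U_{n+1}\times U_n$ at a varying prime, in even depth and without conductor dropping. They single out two problems beyond their method. The first is the bound
\begin{equation}\label{eq:twist}
L(\tfrac12,\pi\otimes\chi)\ll_\pi q^{n/4-\delta}
\end{equation}
for $n\ge4$ and $\chi$ of prime conductor $q$. The second is to prove any subconvex bound on $\GL_3$ or higher when the conductor drops. For standard $L$-functions, we solve the first problem and treat the second in a wide range of cases.

\subsection{Main result}
Set
\[
T(\pi):=\prod_{p\,:\,L(s,\pi_p)=1}p .
\]
A prime occurs here when the parameter of $\pi_p$ has no nonzero inertia invariants.

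\begin{theorem}\label{thm:main}
For $n\ge2$ and $\eta>0$ there is $\delta=\delta(n,\eta)>0$ with the following property. Every unitary cuspidal automorphic representation $\pi$ of $\GL_n/\Q$ with $T(\pi)\ge C(\pi)^\eta$ satisfies
\[
L(\tfrac12,\pi)\ll_{n,\eta}C(\pi)^{1/4-\delta}.
\]
\end{theorem}

Temperedness is not assumed. The central character is arbitrary, so the theorem applies along the whole critical line. If $\pi_p$ is unramified and $\chi_p$ is ramified, then $\pi\otimes\chi$ has trivial Euler factor at $p$. This gives the following.

\begin{corollary}\label{cor:twist}
Let $\chi$ be a primitive Dirichlet character whose conductor $q$ is squarefree and prime to the level of $\pi$. If $q\ge C(\pi)^\eta$, then
\[
L(\tfrac12,\pi\otimes\chi)\ll_{n,\eta}C(\pi)^{1/4}q^{n/4-\delta}
\]
for some $\delta=\delta(n,\eta)>0$. In particular, \eqref{eq:twist} holds for prime $q$ and every $n$.
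\end{corollary}

The same holds for $q$ free of $r$th powers, with constants depending also on $r$.

\begin{example}\label{ex:drop}
Fix $a_1,\dots,a_n\ge1$. Let $\pi_p=\chi_1\boxplus\dots\boxplus\chi_n$, where $\chi_i$ has conductor $p^{a_i}$, and let the other places contribute $p^{O(1)}$ to $C(\pi)$. Theorem~\ref{thm:main} gives a subconvex bound as $p\to\infty$. The conductor drops at $p$ unless the $a_i$ are all equal.
\end{example}

\begin{remark}
The full subconvexity problem remains open. Theorem~\ref{thm:main} does not cover forms of squarefree conductor, where $T(\pi)=1$, nor families ramified only at a fixed prime. Our $\delta$ is very small, and we have not optimized it.
\end{remark}

\subsection{Related results}
Munshi \cite{Mu} proved \eqref{eq:twist} for $n=3$ and prime $q$. See \cite{Ber} for later work and for number fields. Nelson \cite{N2} treated the spectral aspect on $\GL_n$ under uniform parameter growth, with the level appearing to the power $1/2$. For arbitrary $\pi$, Soundararajan and Thorner \cite{ST} save a small power of $\log C(\pi)$.

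\subsection{Division of the proof}
Let $T$ divide $T(\pi)$. Choose $k>n$ with $T^{k-1}$ close to $C(\pi)$, so that $k$ may be much larger than $n$. We represent $L(\frac12,\pi)^k$ as a period of $\pi$ against a packet $\Phi$ of Borel Eisenstein series on $\GL_k$, of level $T$. There are three steps.
\begin{enumerate}
\item We construct local test vectors. The packet $\Phi$ is spherical away from $T$, however ramified $\pi$ may be.
\item We write the period as the integral of $\Phi$ against a sum over rank one matrices $\zeta\xi$, with $\xi$ a row and $\zeta$ a column. Cauchy--Schwarz over $\xi$ recovers the convexity bound. The conductor of $\pi$ enters only through the size of $\zeta$, and our choice of $k$ makes $\zeta$ small compared with $T$.
\item Each term lies in the image of a projector $e_{\zeta\xi}$ in the group algebra of $\GL_k(\Z/T)$. For fixed $\xi$, the sum of these projectors is bounded. We show that when $\zeta$ is small, summing also over $\xi$ saves a power (Theorem~\ref{thm:op}).
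\end{enumerate}
The last step takes the place of the volume bound of \cite{HN}.

\begin{remark}
Several ideas are borrowed. The test vector approach comes from \cite{MV,N1}, and amplification from \cite{DFI}. Packets of Borel Eisenstein series, and the control of their growth by Rankin--Selberg unfolding, are due to Nelson \cite{N2}, who places them on $\GL_{n-1}$. The use of the central direction to prove transversality appears in \cite{N1}. Our test vectors away from $T$ are variants of those in \cite{BKL,JN}, and at $T$ we use Howe's vectors. Lemma~\ref{lem:strat} adapts Xu's idea \cite{Xu} of deducing a stratification from moments over extension fields.
\end{remark}

\subsection{Organization of this paper}
After the notation in \S\ref{sec:not}, \S\S\ref{sec:types}--\ref{sec:op} treat the projectors. The test vectors are built in \S\ref{sec:test} and the packet in \S\ref{sec:eis}. We bound the period in \S\ref{sec:bil} and deduce Theorem~\ref{thm:main} in \S\ref{sec:end}.

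\section{Notation}\label{sec:not}

\subsection{Vectors and matrices}
Fix $k>n\ge2$ and put $d=k(k-1)/2$. Implied constants may depend on $k$ and on the fixed exponents $\eps,\gamma$. The value of $\eps$ may change from line to line.

Let $G=\GL_k$, with center $Z$, upper unitriangular subgroup $N$, modulus character $\delta_N$ and standard maximal compact subgroups $K_v$. We embed $\GL_j$ as the upper left block and put $N_j=N\cap\GL_j$. The $e_i$ are the standard row vectors. Let $U_i\le N$ consist of the matrices whose off-diagonal entries lie in column $i$. Put
\[
P_i=\GL_{i-1}U_i,\quad P=P_k,\quad Y_j=U_{j+2}\cdots U_k,\quad Q_j=\{g\in P:ge_{j+1}^t=e_{j+1}^t\}.
\]
We abbreviate $H=\GL_n$, $Y=Y_n$, $Q=Q_n$. We write $u(x)\in U_{n+1}$ for the element with column $x$. The centralizer of $E:=e_{n+1}^te_k$ is $ZQ$. An additive character $\psi$ defines a character of $N$ through the sum of the superdiagonal entries.

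The groups
\begin{equation}\label{eq:chain}
Q_j^{(i)}=Q_j\cap P_iY_{i-1}\qquad(j+1\le i\le k)
\end{equation}
increase from $\GL_jY_j$ to $Q_j$. For $i\ge j+2$, the group $Y_{i-2}$ is normal in $Q_j^{(i)}$, and the stabilizer of $\psi|_{Y_{i-2}}$ is $Q_j^{(i-1)}$. The groups $P_iY_{i-1}$ form a similar chain from $N$ to $P$.

Locally and adelically, set $\hgt(g)=\|e_kg\|^k/|\det g|$. At finite places, Haar measures give the integral points volume one. Put $[G]=Z(\A)G(\Q)\backslash G(\A)$.

\subsection{The representation $\pi$}
Write $C=C(\pi)=C_\infty\prod_pp^{a_p}$, with $C_\infty\ge1$. Let $\alpha_p$ be the tuple of inverse roots of $L(s,\pi_p)$. Its entries have size at most $p^{1/2-1/(n^2+1)}$ \cite{MS}.

Let $\psi$ be the standard character of $\A/\Q$. We realize $\pi_v$ in its $\psi^{-1}$-Whittaker model, with the invariant norm $\|W\|^2=\int_{N_{n-1}\backslash\GL_{n-1}}|W|^2$ \cite{Be,Ba}. Restriction to $P_n$ is injective. Its image, the Kirillov model, contains every smooth equivariant function of compact support modulo $N_n$ (see \cite{Ja} for $v=\infty$).

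Li \cite{Li} showed that $(\sigma-1)L(\sigma,\pi\times\tilde\pi)\ll C^\eps$ for $1\le\sigma\le3$. Hence
\begin{equation}\label{eq:RS}
\prod_p\prod_{i,j}(1-\alpha_{p,i}\bar\alpha_{p,j}p^{-1-\eps})^{-1}\ll C^\eps,
\end{equation}
and the convexity bound holds in the form
\begin{equation}\label{eq:convex}
\mathcal L(z):=C^{z/2-1/4}L(\tfrac12+z,\pi)\ll C^\eps(1+|z|)^n\qquad(|\Re z|\le\tfrac12).
\end{equation}
Suppose that $\phi\in\pi$ has Whittaker function $\otimes W_v$, with $W_p$ normalized spherical at each unramified $p$. By Li's bound and the Rankin--Selberg formula for the Petersson norm \cite{JS},
\begin{equation}\label{eq:pet}
\|\phi\|^2\ll C^\eps\|W_\infty\|^2\prod_{a_p>0}\|W_p\|^2 .
\end{equation}

\section{Types}\label{sec:types}
In this section, groups are taken over $\F_q$, with a nontrivial additive character $\psi$. The representation $\tau=\Ind_N^P\psi$ is irreducible, of dimension $\asymp q^d$. The Steinberg representation $\rho$ of $G$ has dimension $q^d$ and contains $\tau$ exactly once.

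\begin{lemma}\label{lem:mackey}
Let $y=\zeta e_k\neq0$, with centralizer $Q_y$ in $P$. Then $\tau|_{Q_y}$ is multiplicity free. If $\theta$ is an irreducible constituent, then after conjugation by $P$ we have
\begin{equation}\label{eq:theta}
y=c\,e_{j+1}^te_k,\qquad\theta=\Ind_{\GL_jY_j}^{Q_j}(\sigma\otimes\psi),
\end{equation}
where $c\ne0$, $0\le j<k$, and $\sigma$ is an irreducible generic representation of $\GL_j$. Moreover, $\dim\theta\asymp q^{d-(k-1)}$.
\end{lemma}

\begin{proof}
The $N$-orbit of a nonzero column is determined by the position $j+1$ and value $c$ of its last nonzero entry. Mackey's formula gives one summand for each pair $(j,c)$ occurring in $P\zeta$. After conjugation, that summand is $\Ind_{N_jY_j}^{Q_j}\psi$. Since $\Ind_{N_j}^{\GL_j}\psi$ contains each generic $\sigma$ once, we obtain the representations \eqref{eq:theta}. They are irreducible by Clifford theory along \eqref{eq:chain}.

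We check by induction on $k$ that they are pairwise non-isomorphic. If $e_k\zeta\ne0$, then $j=k-1$ and $\theta=\sigma$. Otherwise, $U_k$ acts on $\theta$ through characters $x\mapsto\psi(\xi x)$, where $\xi\zeta=c$ if $j=k-2$ and $\xi\zeta=0$ if $j<k-2$. The eigenspace is $\sigma$ in the first case, and the analogue of $\theta$ for $\GL_{k-1}$ in the second.

The dimension formula follows from $\dim\sigma\asymp q^{j(j-1)/2}$.
\end{proof}

\begin{definition}
A \emph{type} is a pair $(y_0,\theta)$ as in Lemma~\ref{lem:mackey}. It is \emph{stable} if $\tr y_0=0$, or if the cuspidal support of $\sigma$ does not contain the trivial character.

Let $e_{y_0}\in\mathbb C[P]$ act on $\tau$ as the orthogonal projection onto $\theta$, and as zero on the other irreducible representations of $P$. Set $e_{gy_0g^{-1}}=ge_{y_0}g^{-1}$ for $g\in G$. Set $e_y=0$ if $y$ is not conjugate to $y_0$.
\end{definition}

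\begin{lemma}\label{lem:frame}
For each row $\xi$, we have $\|\sum_\zeta e_{\zeta\xi}\|\ll1$ in every unitary representation. If the type is stable and $\tr y_0\ne0$, then also $\|\sum_\xi\rho(e_{\zeta\xi})\|\ll1$ for each column $\zeta$.
\end{lemma}

\begin{proof}
We may take $\xi=e_k$. The nonzero terms form one $P$-orbit, of size at most $q^{k-1}$. By Schur's lemma, their sum acts on $\tau$ by a scalar at most $q^{k-1}\dim\theta/\dim\tau\ll1$.

For the second claim, restrict $\rho$ to the transpose of $P$. The derivatives of $\rho$ are Steinberg representations. So every $\GL_{k-1}$-constituent outside the transposed analogue of $\tau$ has the trivial character in its cuspidal support. Thus $\theta$ lies in that analogue, and the same argument applies.
\end{proof}

The group $Z_y=\{1+ty:t\in\F_q\}\cap G$ is central in the centralizer of $y$. It therefore acts by a character on the image of $\rho(e_y)$.

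\section{Transversality}\label{sec:trans}
Fix a stable type over $\F_p$.

\begin{proposition}\label{prop:pair}
Let $y_i=\zeta_i\xi_i$ for $i=1,2$. If $\xi_1,\xi_2$ are linearly independent and $\xi_1\zeta_2\ne0$, then $\|\rho(e_{y_1}e_{y_2})\|\ll p^{-1/4}$.
\end{proposition}

\begin{proof}
We omit $\rho$ from the notation. We may assume that both $y_i$ are conjugate to $y_0$. Put $c=\tr y_0$ and $m=(\xi_1\zeta_2)(\xi_2\zeta_1)$. Lemma~\ref{lem:frame} has the following consequence.
\begin{itemize}
\item[$(*)$] Let $v$ be an eigenvector of a subgroup of $G$. Suppose that the orbit of $y$ under this subgroup has $\gg p$ elements. Suppose that they share a row space, or that $c\neq0$ and they share a column space. Then $\|e_yv\|\ll p^{-1/2}\|v\|$.
\end{itemize}
Indeed, $\|e_yv\|$ is constant along the orbit.

\emph{Case $m=0$.} Then $\xi_2\zeta_1=0$, and $1+ty_1$ conjugates $y_2$ to $(\zeta_2+t(\xi_1\zeta_2)\zeta_1)\xi_2$. Apply $(*)$ to $Z_{y_1}$ and to vectors in the image of $e_{y_1}$.

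\emph{Case $m\ne0,c^2$.} The matrix $(\xi_i\zeta_j)$ is invertible. Both groups $Z_{y_i}$ lie in the copy $S$ of $\GL_2$ that preserves $\langle\zeta_1,\zeta_2\rangle$ and fixes $\ker\xi_1\cap\ker\xi_2$ pointwise. Let $e_i'$ be the idempotent of the character by which $Z_{y_i}$ acts on the image of $e_{y_i}$. It suffices to bound $e_{y_1}e_1'e_2'$.

The space of $\SL_2$-invariant vectors is preserved by $e_1'$ and $e_2'$. On it we use $(*)$, with the Borel subgroup of $\SL_2$ that fixes the line through $\xi_1$.

The other irreducible representations of $S$ have dimension at least $p-1$. Let $v$ be a unit $Z_{y_2}$-eigenvector in one of them. Then $\sum_{g\in S}|\langle gv,v\rangle|^2\ll p^3$, and the summand is bi-invariant under $S_2:=Z_{y_2}Z(S)$. For $z=1+ty_1$, we compute
\[
\tr(y_2zy_2z^{-1})=c^2+\frac{t^2m(c^2-m)}{1+tc}.
\]
The left side is $S_2$-bi-invariant, so each double coset contains at most two such $z$. For all but $O(1)$ values of $t$, the trace is neither $0$ nor $c^2$, and then $|S_2zS_2|\gg p^3$. Hence $\sum_{z\in Z_{y_1}}|\langle zv,v\rangle|^2\ll1$. By Cauchy--Schwarz, $\|e_1'v\|^2\ll p^{-1/2}$.

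\emph{Case $m=c^2\ne0$.} After conjugating, we may assume that $y_1=c\,e_k^te_k$ and $y_2=c\binom x1(\xi,1)$, with $\xi x=0$ and $\xi\ne0$. Put
\[
g_t=\begin{pmatrix}1&tx\\0&1\end{pmatrix}\begin{pmatrix}1&0\\-\xi/t&1\end{pmatrix},\qquad D=\frac1{p-1}\sum_{t\ne0}g_t .
\]
We have $y_2=g_1y_1g_1^{-1}$, and the $g_t$ are conjugate under $Z_{y_1}$. Therefore $\|e_{y_1}e_{y_2}\|=\|e_{y_1}De_{y_1}\|$.

The two factors of $g_1$ generate a Heisenberg group of order $p^3$, or a cyclic group if $x=0$. In an irreducible representation of dimension $p$, the character vanishes off the center. Thus $\tr(DD^*)^2$ is $O(p^{-3})$ times the number of solutions of
\[
t_1+t_2=t_3+t_4,\qquad t_1^{-1}+t_2^{-1}=t_3^{-1}+t_4^{-1}.
\]
That number is $O(p^2)$, so $\|D\|\ll p^{-1/4}$. On a nontrivial character, $D$ is a normalized Kloosterman or Ramanujan sum, hence $O(p^{-1/2})$. On the invariant vectors we apply $(*)$ to $y_1$ and the lower triangular subgroup.
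\end{proof}

\section{Operator bounds}\label{sec:op}
Proposition~\ref{prop:pair} suffices when there are few columns $\zeta$. We also need to allow boxes of side almost $p^{1/2}$. For that purpose we show that long products of projectors are usually very small.

\subsection{Bounds for trace functions}
We use the complexity of $\ell$-adic complexes defined in \cite{QST}. It is a geometric invariant, and it is bounded for Artin--Schreier and Kummer sheaves. It remains bounded under tensor products, and under $f^*$ and $f_!$ for maps $f$ of bounded degree. It bounds the dimensions of stalks and, on a line, the number of non-lisse points. These bounds are uniform in $p$ \cite[\S\S6--7]{QST}.

\begin{lemma}\label{lem:strat}
Consider a mixed complex of complexity $O(1)$ on affine $m$-space over $\F_p$, with $m=O(1)$. Suppose that its trace functions $t_q$, for $q=p^f$, are nonnegative and satisfy $\sum_xt_q(x)\le q^{e+o(1)}$ as $f\to\infty$. Then for each $\mathcal S\subseteq\F_p$, the set $\mathcal S^m$ is a union of sets $\mathcal S_0,\dots,\mathcal S_m$ such that $|\mathcal S_r|\ll|\mathcal S|^r$ and $t_p\ll p^{e-r}$ on $\mathcal S_r$.
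\end{lemma}

\begin{proof}
For $x\in\F_p^i$, let $t_q(x)$ denote the sum over the remaining coordinates in $\F_q$. Set $e(x)=\limsup_f\log_qt_q(x)$. By positivity, $e(x,x')\le e(x)$ for all $x'\in\F_p$. We claim that $e(x,x')\le e(x)-1$ for all but $O(1)$ values of $x'$.

The function $x'\mapsto t_q(x,x')$ is the trace function of a complex on the line that is lisse away from $O(1)$ points. On the lisse locus, write its class as $\sum m_i[\mathcal F_i]$, with $m_i\ne0$ and the $\mathcal F_i$ distinct and arithmetically irreducible. If the sum is empty, the claim is clear. Otherwise let $w$ be the largest weight, so that $t_q(x,x')\ll q^{w/2}$ on that locus.

By Deligne's theorem \cite{De}, the quantity $q^{-1-w}\sum_{x'}t_q(x,x')^2$, summed over the $\F_q$-points of the locus, differs by $o(1)$ from
\[
\sum m_im_j\tr\bigl(\mathrm{Frob}^f\mid\mathrm{Hom}_{\rm geom}(\mathcal F_i,\mathcal F_j)\bigr).
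\]
Here $i,j$ run over the sheaves of weight $w$. The Ces\`aro mean over $f$ is $\sum m_i^2>0$. Hence $t_q(x)\ge q^{1+w/2-o(1)}$ for infinitely many $f$, which proves the claim.

For $x\in\F_p^m$, we have $t_{p^f}(x)=\sum n_i\beta_i^f$, with distinct $\beta_i$, nonzero integers $n_i$, and $\sum|n_i|\ll1$. Then $\max|\beta_i|=p^{e(x)}$, so $t_p(x)\ll p^{e(x)}$. Let $\mathcal S_r$ consist of the points with exactly $r$ non-exceptional coordinates.
\end{proof}

\begin{lemma}\label{lem:long}
Fix a type over $\F_p$, an integer $J\ge1$, and rows $\xi_1,\dots,\xi_J$. For $\mathcal S\subseteq\F_p$, the set $\mathcal S^{kJ}$ of tuples $(\zeta_i)$ is a union of sets $\mathcal S_r$, $0\le r\le kJ$, with $|\mathcal S_r|\ll_J|\mathcal S|^r$, on which
\[
\|\rho(e_{\zeta_1\xi_1}\cdots e_{\zeta_J\xi_J})\|\ll_Jp^{(k^2-r)/2}.
\]
\end{lemma}

\begin{proof}
We may assume that $p$ is large and that the type is given by \eqref{eq:theta}. Let $e_\sigma$ be the central idempotent of $\sigma$, and $e_\psi$ the idempotent of $(N,\psi)$. The translates of the $\psi$-eigenvector by $P/N$ form an orthogonal basis of $\tau$. Hence
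\[
e_{y_0}=\sum_{g\in Q_j/N_jY_j}g\,e_\sigma e_\psi\,g^{-1}.
\]

We use two facts about Deligne--Lusztig characters $R_S^\vartheta$ of $\GL_j$. First, each has exactly one generic constituent, of multiplicity $\pm1$, and every generic representation occurs in this way \cite[Thm.~10.7]{DL}. Second, the characters $R_q:=R_S^{\vartheta\circ\mathrm{Norm}}$ of $\GL_j(\F_q)$ are, up to sign, the trace functions of one pure complex over $\F_p$. Geometrically, it is the pushforward of a Kummer sheaf under the Grothendieck--Springer map \cite{Lu,La}. Its complexity is therefore bounded.

Choose $(S,\vartheta)$ for $\sigma$. The generic constituent of $R_q$ and the character $\psi\circ\tr$ define a type over each $\F_q$. Non-generic constituents are killed by $e_\psi$, so the coefficient of $g$ in $e_y$ is
\[
c_q\sum_{\substack{g'\in G,\ h\in\GL_j,\ u\in N\\ g'y_0g'^{-1}=y,\ \ g'hug'^{-1}=g}}R_q(h^{-1})\psi(u)^{-1}.
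\]
Here $c_q$ is real, and $|c_q|$ is comparable to a fixed power of $q$.

Let $t_q(\zeta_1,\dots,\zeta_J)$ be the squared Hilbert--Schmidt norm of $e_{\zeta_1\xi_1}\cdots e_{\zeta_J\xi_J}$ in the regular representation. It is $|G|$ times the coefficient of the identity in a product of $2J$ projectors. Thus $t_q/(|G|c_q^{2J})$ is the trace function of a mixed complex of complexity $O_J(1)$. Applying Lemma~\ref{lem:frame} to $\zeta_J,\dots,\zeta_1$ in turn gives $\sum t_q\ll_J|G|\le q^{k^2}$. Now apply Lemma~\ref{lem:strat}.
\end{proof}

\subsection{Main result}
Let $T$ be squarefree and large, with a stable type at each $p\mid T$. We now write $\rho$ and $e_y$ for the tensor products over $p\mid T$. Put $\beta=1/(40k)$. For $R\ge1$ and a finite set $\mathcal S$ of fractions with denominators prime to $T$, define
\[
\Sigma=\sum_{\xi\in\Z^k\cap[-R,R]^k}\ \sum_{\zeta\in\mathcal S^k}\rho(e_{\zeta\xi}).
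\]

\begin{theorem}\label{thm:op}
Fix $\gamma\in(0,1)$. There is $J=J(k,\gamma)$ such that $\|\Sigma\|\ll T^\eps R^{k-1/J}$ in each of the following cases.
\begin{enumerate}[(a)]
\item $R\le T^\beta$, the numerators and denominators in $\mathcal S$ have size at most $T^\beta$, and either $T$ is prime or all the types have trace zero.
\item $T$ is prime, $R\le T^{1/2}$, and $\mathcal S$ consists of integers of size at most $T^{(1-\gamma)/2}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Sort the $\zeta$ by the index $i$ of their first nonzero entry. For each $i$, divide the rows into $O(R^{k-1})$ lines $\xi_t=\xi+te_i$. On one such line, let $\Sigma_t$ be the sum of $\rho(e_{\zeta\xi_t})$ over those $\zeta$. The elements of $\mathcal S$ are incongruent modulo $T$, so $\|\Sigma_t\|\ll T^\eps$ by Lemma~\ref{lem:frame}. In particular, the line through the origin is negligible.

Expand the $J$th power of the positive operator $\sum_t\Sigma_t$. Tuples with a repeated index contribute $O(T^\eps R^{J-1})$. It therefore suffices to prove, for some bounded $J$, that
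\begin{equation}\label{eq:goal}
\|\Sigma_{t_1}\cdots\Sigma_{t_J}\|\ll T^\eps/R\qquad\text{for distinct }t_1,\dots,t_J .
\end{equation}

Consider three consecutive nonzero projectors, attached to $(\xi_{t'},\zeta')$, $(\xi_t,\zeta)$ and $(\xi_{t''},\zeta'')$. In trace zero, $\xi_t\zeta\equiv0$ and $\xi_{t'}\zeta\equiv(t'-t)e_i\zeta$. So Proposition~\ref{prop:pair} applies at every $p\mid T$ that does not divide the numerator of $(t'-t)e_i\zeta$. In nonzero trace, $T$ is prime and the three rows are pairwise independent in a common plane. Since $\xi_t\zeta\not\equiv0$, one of $\xi_{t'}\zeta$ and $\xi_{t''}\zeta$ is nonzero, and Proposition~\ref{prop:pair} applies again. The triple product thus has norm $\ll T^{-1/4+\beta}$ in case (a), and $\ll T^{-1/4}$ in case (b).

In case (a), take $J=3$. There are $O(T^{6k\beta})$ triples of columns, and \eqref{eq:goal} follows.

In case (b), take $J$ divisible by $3$. By Lemma~\ref{lem:long}, the left side of \eqref{eq:goal} is
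\[
\ll_J\sum_rT^{(1-\gamma)r/2}\min\bigl(T^{-J/12},T^{(k^2-r)/2}\bigr)\ll_JT^{k^2/2-\gamma J/12}.
\]
Here we used $\min(a,b)\le a^\gamma b^{1-\gamma}$. This is $O(1/T)$ for $J$ large enough.
\end{proof}

\section{Construction of test vectors}\label{sec:test}
From now on, $T$ is a divisor of $T(\pi)$ whose prime factors exceed a large constant $p_0(k)$. We assume that $C<T^k$, and that $T$ is prime if $k=n+1$. Put
\[
\Delta=C/T^{k-1},\qquad M=\Delta/C_\infty\in\Q .
\]

\subsection{Overview}
A \emph{test function} at $v$ is a smooth map $f_v:Z_v\backslash G_v\to\pi_v$ satisfying
\[
f_v(yhg)=\psi(y)^{-1}|\det h|^{(k-n-1)/2}\pi_v(h)f_v(g)\qquad(y\in Y,\ h\in H).
\]
We require it to have compact support modulo $ZP_{n+1}Y$ and to be Schwartz along $U_{n+1}$. Its norm is the $L^2$-norm over $ZHY\backslash G$. For a row $z\in\Q_v^n$, define
\[
\hat f_v(g,z)=\int_{\Q_v^n}f_v(u(x)g)\psi(zx)\,dx,\qquad\cW_v(g)=\hat f_v(g,e_n)(1).
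\]
Then $\cW_v$ transforms on the left under $N$ by $\psi^{-1}$, and
\begin{equation}\label{eq:hat}
\hat f_v(hg,e_n)=|\det h|^{(k-n+1)/2}\pi_v(h)\hat f_v(g,e_nh).
\end{equation}
Plancherel's formula in $x$ gives $\|\cW_v\|_{L^2(ZN\backslash G)}\asymp\|f_v\|$.

We will prescribe $\cW_v$ and control the size of $g^{-1}Eg$ on the support of $f_v$. For this, note that $u(x)^{-1}Eu(x)=(e_{n+1}^t-x)e_k$.

\subsection{Primes not dividing $T$}
Let $W^\circ\in\pi_p$ be the newvector with $W^\circ(1)=1$. Let $f_p$ be right $K_p$-invariant and supported on $ZP_{n+1}YK_p$, with $\hat f_p(1,z)$ as follows.
\begin{itemize}
\item If $a_p=0$, it is $1_{\Z_p^n}(z)W^\circ$.
\item If $a_p>0$, it is $\pi_p(\kappa)^{-1}W^\circ$ for $z=e_n\kappa$ with $\kappa\in H(\Z_p)$, and zero for all other $z$.
\end{itemize}
This function of $z$ is periodic modulo $p^{a_p}$. Hence
\begin{equation}\label{eq:supp}
\|f_p\|\ll1,\qquad Mg^{-1}Eg\ \text{ is integral on the support of }f_p .
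\end{equation}
We apply \eqref{eq:hat} and the formula for the newvector on the torus (Shintani's formula, and \cite[Thm.~4.1]{Mi} in the ramified case). For partitions $\lambda$ with $\lambda_k=0$, this gives
\begin{equation}\label{eq:schur}
\cW_p(p^\lambda)=\delta_N^{1/2}(p^\lambda)\,p^{-|\lambda|/2}s_\lambda(\alpha_p),
\end{equation}
where $s_\lambda$ is the Schur polynomial.

\subsection{The real place}

\begin{lemma}\label{lem:capelli}
Each element of $\mathfrak{gl}_n(\R)$ acts in the Kirillov model of $\pi_\infty$ as $\sum_{i=0}^nc_iD_i$. The $D_i$ are differential operators independent of $\pi$, and the $c_i$ are scalars of size $O(C_\infty)$.
\end{lemma}

\begin{proof}
Let $\mathfrak c_0=1,\mathfrak c_1,\dots,\mathfrak c_n$ be the coefficients of the Capelli determinant. They act by scalars $c_i$ that are affine in each coordinate of the infinitesimal character. Thus $c_i\ll C_\infty$.

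Give the matrix unit $E_{rs}$ the degree $r-s+1$. Then $\mathfrak c_i$ has degree at most $i$, and each of its monomials has at most one factor from the last row. Reorder so that $\mathrm{Lie}(N_n)$ comes first and the last row second. Modulo the right ideal generated by the $X+d\psi(X)$, $X\in\mathrm{Lie}(N_n)$, we get
\[
\mathfrak c_i\equiv A_{i0}+\sum_sE_{ns}A_{is}.
\]
Here the $A_{is}$ are polynomials in the $E_{rs'}$ with $s'\le r<n$, all of which have positive degree.

By comparing degrees, $A_{is}=0$ for $1\le s<n+1-i$, and $A_{i,n+1-i}$ is constant. That constant comes from the cycle on the last $i$ indices and is nonzero. Solving this triangular system gives $E_{ns}\equiv\sum_i\mathfrak c_iB_{si}$, with $B_{si}$ in the enveloping algebra of $P_n$.

This expresses $(XW)(1)$ in the required form for every $X$. For $g\in P_n$, apply it to $\mathrm{Ad}(g)X$ and $\pi_\infty(g)W$.
\end{proof}

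\begin{lemma}\label{lem:arch}
Fix $\cW_\infty\in C_c^\infty(ZN\backslash G(\R)/K_\infty,\psi^{-1})$. It arises from a right $K_\infty$-invariant test function with $\hat f_\infty(g,0)=0$ and $\|f_\infty\|\ll1$. For $D\ge1$, the restriction of $f_\infty$ to $\|g^{-1}Eg\|\ge DC_\infty$ has norm $O_A(D^{-A})$ for every $A$.
\end{lemma}

\begin{proof}
Let $\hat f_\infty(g,e_n)$ be the vector with Kirillov function $h\mapsto|\det h|^{-(k-n+1)/2}\cW_\infty(hg)$. Extend it to all $z\ne0$ by \eqref{eq:hat}, and invert the Fourier transform.

The result is supported on $ZP_{n+1}Y\Omega$ for a fixed compact set $\Omega$. For $g\in\Omega$, the function $\hat f_\infty(g,\cdot)$ is supported in a fixed compact subset of $\R^n-\{0\}$. By Lemma~\ref{lem:capelli}, its derivatives of order $A$ have norm $O_A(C_\infty^A)$. Integration by parts gives $\|f_\infty(u(x)g)\|\ll_A(C_\infty/|x|)^A$, and Plancherel's formula gives the same decay for the $L^2$-tail in $x$. Finally, $\|(u(x)g)^{-1}Eu(x)g\|\asymp1+|x|$.
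\end{proof}

\subsection{Howe vectors}\label{sec:howe}
Let $p\mid T$. Put $\psi_0(x)=\psi(x/p)$ and $\mathbf t=\diag(p^{1-k},\dots,p^{-1},1)$. Let $K(p)$ be the principal congruence subgroup and $w_0$ the long Weyl element. Let $I(s)$ be the unramified principal series with parameter $s\in\mathbb C^k$.

Let $v_0\in I(s)$ be supported, in the compact picture, on the preimage of the open Bruhat cell modulo $p$, with $v_0(w_0u\kappa)=\psi_0(u)$ for $u\in N(\Z_p)$ and $\kappa\in K(p)$. It is the $\psi_0$-eigenvector in the Steinberg constituent $\rho$ of $I(s)^{K(p)}$, and $\|v_0\|\asymp1$. Write $W_v$ for the Jacquet integral of $v$ with respect to $\psi_0$. Then $W_{v_0}(1)=1$.

Suppose that $W_{v_0}(h)\ne0$ with $h\in\GL_{k-1}$. Equivariance under $U_k(\Z_p)$ forces $e_{k-1}h\equiv e_{k-1}\bmod p$. Repeating this with $U_{k-1},\dots,U_2$ shows that $W_{v_0}|_P$ is supported on $N(P\cap K(p))$. Hence, for $v\in\tau\subset\rho$, the function $W_v|_P$ is supported on $NP(\Z_p)$ and is independent of $s$. Moreover,
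\begin{equation}\label{eq:finnorm}
\|v\|^2\asymp\sum_{N(\F_p)\backslash P(\F_p)}|W_v|^2 .
\end{equation}

By a change of variables, the Jacquet integral of $v_0$ with respect to $\psi$ is
\begin{equation}\label{eq:jac}
p^{\sum_i(i-1)s_i}\,W_{s,p}(g),\qquad W_{s,p}(g):=\delta_N^{1/2}(\mathbf t)W_{v_0}(\mathbf t^{-1}g).
\end{equation}
For imaginary $s$, its Kirillov norm is $\asymp1$. Since $I(s)$ is then irreducible, the Jacquet integral multiplies all norms by a common factor $\asymp1$.

\subsection{Large values of Whittaker functions}
Still $p\mid T$. Since $L(s,\pi_p)=1$, the Swan conductor of $\pi_p$ is $b:=a_p-n\ge0$. In this subsection we use the $\psi_0^{-1}$-Whittaker model.

\begin{lemma}\label{lem:large}
There are $x_0\in\Q_p^n$ with $|x_0|=p^b$ and a unit vector $W\in\pi_p$ with the following property. The projection of $h\mapsto W(h)\psi_0(e_nhx_0)$ from $L^2(H(\Z_p))$ to $L^2(H(\F_p))$ has squared norm $\gg p^{-nb}$.
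\end{lemma}

\begin{proof}
Let $j\in\{n-1,n\}$. Let $\sigma$ be a unitary depth zero supercuspidal representation of $\GL_j(\Q_p)$, with cuspidal type $\bar\sigma$. A function of type $\bar\sigma$ that is left $\psi_0^{\pm1}$-equivariant is supported on $\bigcup_rp^rN_j\GL_j(\Z_p)$. Indeed, invariance modulo $p$ bounds the simple roots from above, and cuspidality bounds them from below.

Exclude the $O(1)$ types $\bar\sigma$ whose inertial parameter meets that of $\pi_p$. By the local Langlands correspondence, $\tilde\pi_p\times\sigma$ then has no inertia invariants, and its conductor exponent is $j(n+b)$. Thus
\begin{equation}\label{eq:gamma}
\gamma(s,\tilde\pi_p\times\sigma,\psi_0)=\epsilon_\sigma\,p^{jb(1/2-s)},\qquad|\epsilon_\sigma|=1 .
\end{equation}
We apply the local functional equations of \cite{JPSS}. We write $\widetilde W(g)=W(w\,{}^tg^{-1})$, with $w$ the long Weyl element.

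First take $j=n-1$. Let $W_1\in\tilde\pi_p$ be a unit vector whose Kirillov function $\phi$ has type $\bar\sigma^\vee$ and is supported on $N_{n-1}\GL_{n-1}(\Z_p)$. Its zeta integrals against vectors of type $\bar\sigma$ are constant in $s$. Comparing powers of $p^s$ in the functional equation shows that $\widetilde W_1|_{\GL_{n-1}}$ is supported on the single shell $r=-b$, and has norm one.

Thus $W:=\widetilde W_1$ is a unit vector fixed by $U_n(p^{b+1}\Z_p)$. The central character of $\pi_p$ has conductor exponent at most $b+1$. By the Iwahori factorization, $W_1$ is fixed by every $\kappa\equiv1\bmod p$ with $e_n\kappa\equiv e_n\bmod p^{b+1}$.

Now take $j=n$. Choose $W_2\in\sigma$ of type $\bar\sigma$ with Kirillov function $\bar\phi$. Its norm in $L^2(H(\Z_p))$ is one. Let $\Psi$ be the indicator function of $e_n+p^{b+1}\Z_p^n$. By the invariance just shown,
\[
\int_{N_n\backslash H}W_1(h)W_2(h)\Psi(e_nh)|\det h|^s\,dh
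\]
is a constant $\asymp p^{-n(b+1)}$.

The self-dual Fourier transform of $\Psi$ is $p^{n/2-n(b+1)}\psi_0(\pm z_n)1_{p^{-b}\Z_p^n}(z)$. By \eqref{eq:gamma}, only the shell $r=-b$ contributes to the dual integral. Evaluating at $s=1/2$, with $x_0=\pm p^{-b}e_n^t$, we get
\[
\Bigl|\int_{H(\Z_p)}W(h)\widetilde W_2(h)\psi_0(e_nhx_0)\,dh\Bigr|^2\asymp p^{-n(b+1)} .
\]
There are $\gg p^n$ admissible types $\bar\sigma$. The corresponding $\widetilde W_2$ are orthonormal in $L^2(H(\F_p))$. Summing over them proves the lemma.
\end{proof}

\subsection{Main local result}

\begin{proposition}\label{prop:local}
For $p\mid T$, there are a stable type over $\F_p$ and a test function $f_p$, with $\|f_p\|\asymp1$, that have the following properties.
\begin{enumerate}[(i)]
\item The type has trace zero if $k>n+1$.
\item If $f_p$ is nonzero on $gK_p$, then $y=Mg^{-1}Eg$ is integral. Every linear functional of $f_p(g\kappa)$, viewed as a function of $\kappa\in K_p$, has the form $\langle v,\rho(\kappa)v_0\rangle$ with $v$ in the image of $\rho(e_y)$.
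\item There is $c_p\gg1$ such that, for $\sum s_i=0$ and $\Re w$ large,
\[
\int_{ZN\backslash G}W_{s,p}\,\cW_p\,\hgt^{-w}=c_p\,p^{d(w-1/2)} .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
We work first with $\psi_0$ in place of $\psi$. Define an antilinear map $A:\tau\to\pi_p$ by
\[
\langle W,Av\rangle=\int_{N_n\backslash H}W_v(hu(x_0))W(h)\,dh=\int_{H(\Z_p)}W_v(h)W(h)\psi_0(e_nhx_0)\,dh .
\]
Let $\zeta_0=p^b(e_{n+1}^t-x_0)$, which is a primitive column.

Let $\tau'\subseteq\tau$ be the span of $P_{n+1}(\F_p)v_0$. It is the analogue of $\tau$ for $\GL_{n+1}$. By \eqref{eq:finnorm} and Lemma~\ref{lem:large}, the form $\|Av\|^2$ on $\tau'$ has an eigenvalue $\gg p^{-nb-n(n+1)/2}$.

This form is invariant under the stabilizer of $\zeta_0$ in $P_{n+1}(\F_p)$. Indeed, each element of the stabilizer lifts to an element of $P_{n+1}(\Z_p)$ fixing $\zeta_0$, and such a lift equals $u(x_0)^{-1}hu(x_0)$ with $h\in H(\Z_p)$. By Lemma~\ref{lem:mackey}, the eigenspace contains a constituent $\theta'$ of dimension $\gg p^{n(n-1)/2}$.

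Put $y_0=\zeta_0e_k$. By \eqref{eq:theta}, the space $\theta'$ generates an irreducible $Q_{y_0}$-module $\theta\subset\tau$, and
\[
\|Ae_{y_0}\|_{\rm HS}^2\gg p^{-nb-n}.
\]
If $k>n+1$, then $\tr y_0=0$. If $k=n+1$, then $C<p^k$ forces $b=0$, and $A$ embeds the dual of $\theta$ in the vectors of $\pi_p$ of level $p$. Since $L(s,\pi_p)=1$, the supercuspidal support of $\pi_p$ contains no unramified character. The type is therefore stable in both cases.

Define $f$, supported on $ZHYu(x_0)K_p$, by
\[
f(u(x_0)\kappa)=A(e_{y_0}\kappa v_0).
\]
This is consistent because $K_p\cap u(x_0)^{-1}HYu(x_0)$ centralizes $y_0$, and $A$ has the required equivariance under that group. The support has volume $V_0\asymp p^{nb}$ in $ZHY\backslash G$. By Schur orthogonality,
\[
\|f\|^2=V_0\,p^{-d}\|v_0\|^2\|Ae_{y_0}\|_{\rm HS}^2\gg p^{-n-d}.
\]

Let $\cW$ be attached to $f$. Unfolding gives
\[
\int_{ZN\backslash G}W_{v_0}\cW\,\hgt^{-w}
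=V_0\int_{K_p}\int_{N_n\backslash H}W_{\kappa v_0}(hu(x_0))\,f(u(x_0)\kappa)(h)\,|\det h|^{w-\frac{k-n-1}2}\,dh\,d\kappa .
\]
Schur orthogonality turns the integral over $\kappa$ into a sum over an orthonormal basis of $\theta$. For those vectors, only $|\det h|=1$ contributes. The result is $\|f\|^2$. Plancherel's formula for $\psi_0$ gives $\|\cW\|\asymp p^{-n/2}\|f\|$. After rescaling so that $\|\cW\|=1$, the integral is thus $\gg p^{-d/2}$.

To return to $\psi$, put $\cW_p(g)=\delta_N^{1/2}(\mathbf t)\cW(\mathbf t^{-1}g)$, which again has norm one. It is attached to a multiple $f_p$ of $g\mapsto\pi_p(\mathbf t_H)f(\mathbf t^{-1}g)$, where $\mathbf t_H$ is the upper left block of $\mathbf t$. Since $\hgt(\mathbf tg)=p^{-d}\hgt(g)$, we obtain (iii).

The support of $f_p$ is $ZHYg_0K_p$, with $g_0=\mathbf tu(x_0)$. We have $g_0^{-1}Eg_0=p^{k-1-a_p}y_0$. So $Mg_0^{-1}Eg_0$ is a unit multiple of $y_0$. Replacing $y_0$ by that multiple gives (ii).
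\end{proof}

\section{Eisenstein series}\label{sec:eis}
For $\sum s_i=0$, let $\varphi_s$ be the section of the Borel principal series of $G(\A)$ that equals $v_0$ at each $p\mid T$ and is normalized spherical elsewhere. Let $\zeta^*$ be the completed Riemann zeta function with the factors at $T$ removed. Put
\[
\nu(s)=T^{-\sum_i(i-1)s_i}\prod_{i<j}\zeta^*(1+s_i-s_j),\qquad\Eis^*(s)=\nu(s)\Eis(\varphi_s).
\]
By \eqref{eq:jac}, the Whittaker function of $\Eis^*(s)$ is $\prod_vW_{s,v}$. Here $W_{s,v}$, for $v\nmid T$, is the usual Weyl-invariant spherical Whittaker function.

Intertwining operators act by scalars on $\rho$, which occurs once in $I(s)$. Comparing Whittaker functions at $g_p=\mathbf t$ shows that they carry $\nu(s)\varphi_s$ to $\nu(ws)\varphi_{ws}$. In particular, $\Eis^*(s)$ is symmetric in $s$.

For $\mu\in\R^k$ with $\sum\mu_i=0$, define
\[
\Phi=\int_{\Re s=0}\omega(s)e^{\langle\mu,s\rangle}\Eis^*(s)\,ds,\qquad\omega(s)=e^{\sum s_i^2}\prod_{i\ne j}(s_i-s_j).
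\]
A point $g\in[G]$ determines a Euclidean lattice of covolume one. Let $\mathcal N_g(R)$ be the number of its vectors of length at most $R$.

\begin{proposition}\label{prop:eis}
If $\max|\mu_i|\le(\log T)/4k$, then $\int_{[G]}|\Phi(g)|^2\mathcal N_g(1)\,dg\ll T^\eps$.
\end{proposition}

\begin{proof}
We may replace $\omega(s)e^{\langle\mu,s\rangle}$ by its symmetrization $\omega_\mu$. The product $\omega_\mu\nu$ is holomorphic for $|\Re(s_i-s_j)|<1$ and has Gaussian decay. Langlands' Plancherel theorem \cite{MW} bounds the norm of a packet by the $L^2$-norm of its sections. Hence $\|\Phi\|\ll T^\eps$.

By unfolding the sum over primitive vectors, it remains to bound
\[
\int_{Z(\A)P(\Q)\backslash G(\A)}|\Phi|^2\,\hgt^{-1/k}1_{\hgt\le1}.
\]
Apply Parseval's identity along $U_k,U_{k-1},\dots$ in turn. We obtain one term for each $0\le i<k$. Put $r=k-i$. The term involves the constant term of $\Phi$ along the parabolic of type $(i,r)$, followed by the Whittaker coefficient on $\GL_r$. Its square is integrated over
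\[
m_1\in\GL_i(\Q)\backslash\GL_i(\A),\qquad m_2\in N_r(\A)\backslash\mathrm{PGL}_r(\A),\qquad\kappa\in\textstyle\prod_vK_v,
\]
against the inverse of the modulus character. In this term we majorize the weight by
\begin{equation}\label{eq:weight}
\hgt^{-(1+\eps)r/k}=\Bigl(\hgt_r(m_2)^{-1}\,|\det m_1|^{r/k}\,|\det m_2|^{-i/k}\Bigr)^{1+\eps},
\end{equation}
where $\hgt_r$ is the height on $\GL_r$.

By symmetry, the normalized constant term is $\binom ki\int\omega_\mu(s)\nu(s)\Eis^{\GL_i\times\GL_r}(\varphi_s)\,ds$. Shift the first $i$ coordinates of $s$ by $-(1+\eps)r/2k$, and the last $r$ by $(1+\eps)i/2k$. This shift is central in the Levi subgroup and crosses no pole. After squaring, it cancels the determinants in \eqref{eq:weight}.

The shift multiplies the power of $T$ in $\nu$ by $T^{-(1+\eps)ir/4}$. For $i>0$, this compensates for the factor at most $T^{1/4}$ that comes from $\mu$. For $i=0$, there is no shift.

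Now use Minkowski's inequality in the traceless parameters of $\GL_r$, and the Plancherel theorem on $\GL_i$. We are left with the integrals $\int|W|^2\hgt_r^{-1-\eps}$, for Whittaker functions $W$ of unitary principal series on $\GL_r$.

Away from $T$, the factors of $\nu$ belonging to the last block normalize $W$. The product of the local integrals is then $\ll\prod_{j,j'>i}|\zeta^*(1+\eps+s_j-s_{j'})|\ll1$, by \cite{JS} at the primes and \cite{St} at infinity.

At $p\mid T$, invariance modulo $p$ gives $\hgt_r\ge p^{-k^2}$ on the support of $W$. The integral with weight $\hgt_r^{-1}$ is the squared Kirillov norm. By \S\ref{sec:howe}, the local integral is therefore $\ll p^{k^2\eps}$ times the squared norm of the section. Integrating over $\kappa$ completes the proof.
\end{proof}

\section{Bilinear forms estimates}\label{sec:bil}

\subsection{Statement of result}
Fix a nonzero $V\in C_c^\infty(\R_{>0})$, and let $X>0$. Let $\phi_g\in\pi$ have Whittaker function $\otimes_vf_v(g_v)$. Put
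\[
f(g)=V(\hgt(g)/X)\,\phi_g(1),\qquad\cW(g)=V(\hgt(g)/X)\prod_v\cW_v(g_v).
\]
The function $\cW$ has compact support modulo $Z(\A)N(\A)$. Define
\[
F(g)=\sum_{g'\in N(\Q)\backslash P(\Q)}\cW(g'g),\qquad F^\flat(g)=\sum_{g'\in HY(\Q)\backslash Q(\Q)}f(g'g).
\]

Apply Poisson summation on $U_{n+1}$, where the zero frequency vanishes by Lemma~\ref{lem:arch}. Then apply the Whittaker expansion of cusp forms on $H$. This shows that $F$ is the sum of $f$ over $HY(\Q)\backslash P(\Q)$. The sums converge absolutely, because $f$ is Schwartz along $U_{n+1}$ and only finitely many cosets of $P_{n+1}Y(\Q)$ contribute. Consequently,
\begin{equation}\label{eq:two}
\Theta(g):=\sum_{g'\in ZP(\Q)\backslash G(\Q)}F(g'g)=\sum_yF_y(g).
\end{equation}
Here $y=g'^{-1}Eg'$ runs over the rational conjugates of $E$, and $F_y(g)=F^\flat(g'g)$.

Put $\gamma_k=\beta/(100k)$. We consider two situations.
\begin{enumerate}[(A)]
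\item $T^{-\gamma}\le\Delta\le T^\gamma$, with $\gamma=\gamma_k$. Put $B=T^{\beta/2}$, and let $\mathcal P$ be the set of primes in $[B,2B]$ at which $\pi$ is unramified.
\item $T$ is prime and $T^\gamma\le\Delta\le T^{1-\gamma}$, for some fixed $\gamma>0$. Put $B=1$ and $\mathcal P=\{1\}$.
\end{enumerate}
Let $\mathcal H_\ell\Theta(g)=\ell^{-(k-1)/2}\sum_b\Theta(gb)$, where $b$ runs over $K_\ell\diag(\ell^{-1},1,\dots,1)K_\ell/K_\ell$. Let $\mathcal H_1$ be the identity, and let $\mathcal H$ be the average of the $\mathcal H_\ell$ over $\ell\in\mathcal P$. Set
\[
X=\Delta^{k/2}e^{\mu_0},\qquad I(\mu,\mu_0)=\int_{[G]}\Phi\cdot\mathcal H\Theta .
\]

\begin{theorem}\label{thm:period}
In either situation, there is $\delta_1=\delta_1(k,\gamma)>0$ such that
\[
I(\mu,\mu_0)\ll X^{1/2}T^{-\delta_1}
\]
whenever $\max|\mu_i|\le(\log T)/4k$ and $|\mu_0|\le(\gamma/8)\log T$.
\end{theorem}

\subsection{Setup for the proof}

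\begin{lemma}\label{lem:norms}
On $Z(\A)Q(\Q)\backslash G(\A)$, we have $\|F^\flat\|^2\ll T^\eps$. The region $\|g_\infty^{-1}Eg_\infty\|\ge DC_\infty$ contributes $O_A(T^\eps D^{-A})$. On $Z(\A)P(\Q)\backslash G(\A)$, we have $\|\mathcal HF\|^2\ll T^\eps/B$.
\end{lemma}

\begin{proof}
At each step of the chain \eqref{eq:chain}, distinct cosets give distinct characters of $Y_{i-2}(\A)$. By Parseval's identity, $\|F^\flat\|$ equals the norm of $f$ on $Z(\A)HY(\Q)\backslash G(\A)$. This remains true after inserting a left $Q(\A)$-invariant cutoff. The first two claims now follow from \eqref{eq:pet} and the local bounds in \S\ref{sec:test}.

Similarly, $\|\mathcal HF\|=\|\mathcal H\cW\|$. By Mellin inversion, it suffices to treat $\cW^w=\hgt^{-w}\prod\cW_v$ with $\Re w=\eps$. At $p\mid T$, we have $\hgt\ge p^{-k^2}$ on the support. So \eqref{eq:schur}, Cauchy's identity and \eqref{eq:RS} give $\|\cW^w\|\ll T^\eps$. This settles (B).

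In (A), the component at $\ell$ is the sequence $c(\lambda)=s_\lambda(\ell^{-1/2-w}\alpha_\ell)$, indexed by dominant weights modulo the center. The adjoint of $\mathcal H_\ell$ sends it to $\sum_ic(\lambda+e_i)$, and has norm at most $k$. By Pieri's rule, the terms with $i<k$ sum to $\ell^{-1/2-w}\tr(\alpha_\ell)c(\lambda)$. The term $i=k$ is orthogonal to $c$ unless $k=n+1$. In that case, its inner product with $c$ has size at most $\ell^{-n/2}\|c\|^2$. Hence
\[
\|\mathcal H\cW^w\|^2\ll\frac{T^\eps}{|\mathcal P|^2}\Bigl(|\mathcal P|+\Bigl(\sum_{\ell\in\mathcal P}\frac{1+|\tr\alpha_\ell|}{\sqrt\ell}\Bigr)^2\Bigr)\ll\frac{T^\eps}B,
\]
by Cauchy--Schwarz and \eqref{eq:RS}.
\end{proof}

\subsection{The proof}
Put $R=(XB)^{1/k}$. In (A), we have $T^{49\gamma}\le R\le T^{51\gamma}$. In (B), both $R$ and $\Delta/R$ lie between $T^{7\gamma/16}$ and $T^{1/2-7\gamma/16}$. Let $\Lambda=T^{\delta_0}$, with $\delta_0>0$ small in terms of $k$ and $\gamma$. We split $[G]$ according to whether the last successive minimum of the lattice exceeds $\Lambda$.

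\emph{The cusp.} Suppose that it does. In terms of the successive minima $m_i$, we have $\mathcal N_g(R)\asymp\prod\max(1,R/m_i)$. Hence $\mathcal N_g(R)\ll R^k\Lambda^{-1}\mathcal N_g(1)$.

The function $\mathcal HF$ is supported where $\hgt\ll R^k$. Unfold the first sum in \eqref{eq:two} and apply Cauchy--Schwarz. By Proposition~\ref{prop:eis} and Lemma~\ref{lem:norms}, the square of the contribution to $I$ is
\begin{equation}\label{eq:cusp}
\ll R^k\Lambda^{-1}\|\mathcal HF\|^2\int_{[G]}|\Phi|^2\mathcal N_g(1)\ll T^\eps X/\Lambda .
\end{equation}

\emph{The bulk.} The remaining points are represented by $g\kappa$, with $\kappa\in G(\widehat\Z)$ and $g\in\SL_k(\R)$. We may arrange that $\|g\|\ll\Lambda$ and $\|g^{-1}\|\ll\Lambda^{k-1}$. The integrand depends only on $\kappa$ modulo $T$, so we take $\kappa\in\prod_{p\mid T}K_p$. Use the second sum in \eqref{eq:two}, whose terms are $F_y(gb\kappa)$.

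The number of nonzero terms with $\|g^{-1}yg\|\le2DC_\infty$ is $(TD)^{O(1)}$. By Cauchy--Schwarz on dyadic ranges and Lemma~\ref{lem:norms}, the terms with $\|g^{-1}yg\|\ge T^\eps C_\infty$ are negligible.

Consider one of the remaining terms. The element $b$ determines a sublattice of index $\ell$ in $\Z^k$. By \eqref{eq:supp} and Proposition~\ref{prop:local}, the matrix $My$ preserves that sublattice. Write $My=\zeta\xi$, with $\xi$ primitive in the sublattice. Then $\zeta$ lies in the dual lattice, so $\ell\zeta\in\Z^k$. The cutoff $V$ forces $\|\xi g\|^k/\ell\asymp X$. Since $MC_\infty=\Delta$, we obtain
\[
\|\xi\|\ll R\Lambda^{k-1},\qquad\|\zeta\|\ll T^\eps\Lambda\Delta/R .
\]

In (A), this gives $\|\zeta\|<1$. Thus $\zeta$ is not integral, and it determines both $\ell$ and the sublattice. In either situation, the map $(\ell,b,y)\mapsto(\xi,\zeta)$ is therefore injective. For small $\delta_0$, its image lies in a range covered by Theorem~\ref{thm:op}. We use case (a) in situation (A), and case (b), with $\gamma/2$ in place of $\gamma$, in situation (B).

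By Proposition~\ref{prop:local}, we have $F_y(gb\kappa)=\langle v_{\xi,\zeta},\rho(\kappa)v_0\rangle$, with $v_{\xi,\zeta}$ in the image of $\rho(e_{\zeta\xi})$. Vectors $v_i$ in the images of orthogonal projectors $e_i$ satisfy $\|\sum v_i\|^2\le\|\sum e_i\|\sum\|v_i\|^2$. We combine this with Schur orthogonality in $\kappa$, and then integrate over $g$. Up to a negligible error,
\[
\int_{\rm bulk}|\mathcal H\Theta|^2\ll T^\eps(R\Lambda^k)^{k-1/J}\,|\mathcal P|^{-2}\sum_{\ell}\ell^{1-k}\sum_b\|F^\flat\|^2\ll T^\eps X\Lambda^{k^2}R^{-1/J}.
\]
We have $\|\Phi\|\ll T^\eps$ and $R\ge T^{\gamma/4}$. For small $\delta_0$, this estimate and \eqref{eq:cusp} prove Theorem~\ref{thm:period}.\qed

\section{Completion of the proof}\label{sec:end}

\begin{proposition}\label{prop:final}
In situation (A) or (B), we have $L(\frac12,\pi)\ll C^{1/4}T^{-\delta}$ for some $\delta=\delta(k,\gamma)>0$.
\end{proposition}

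\begin{proof}
Fix $\cW_\infty$, independently of $\pi$, so that the entire function
\[
Z_\infty(s,w)=\int_{ZN\backslash G(\R)}W_{s,\infty}\cW_\infty\hgt^{-w}
\]
is not identically zero. Let $\widetilde V$ be the Mellin transform of $V$. Let $\mathcal A(s)$ be the average of $\sum_i\ell^{-s_i}$ over $\ell\in\mathcal P$ in (A), and let $\mathcal A(s)=1$ in (B). Put
\[
\mathcal G_0(s,w)=\omega(s)\widetilde V(w)Z_\infty(s,w),\qquad\mathcal G(s,w)=\mathcal G_0(s,w)\,\mathcal A(s)\prod_{i=1}^k\mathcal L(w+s_i).
\]

Unfold $I$ to $Z(\A)N(\A)\backslash G(\A)$ and insert the Mellin expansion of $V$. By \eqref{eq:schur} and Cauchy's identity, a prime $p\nmid T$ contributes $\prod_iL(\frac12+w+s_i,\pi_p)$. At $p\mid T$ the Euler factor is trivial, and Proposition~\ref{prop:local}(iii) applies. Since $XT^d=C^{k/2}e^{\mu_0}$, we find
\[
I(\mu,\mu_0)=c\,\Delta^{k/4}\,\widehat{\mathcal G}(\mu,\mu_0),\qquad
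\widehat{\mathcal G}(\mu,\mu_0):=\iint_{\Re s=0,\ \Re w=0}\mathcal G(s,w)e^{\langle\mu,s\rangle+\mu_0w}\,ds\,dw,
\]
with $|c|\gg T^{-\eps}$.

In the range of Theorem~\ref{thm:period}, we deduce that $\widehat{\mathcal G}\ll T^{\eps-\delta_1}e^{\mu_0/2}$. For all $(\mu,\mu_0)$, contour shifts and \eqref{eq:convex} give
\[
\widehat{\mathcal G}\ll T^\eps e^{-|\mu_0|/4}\min\bigl(1,Be^{-\max|\mu_i|/4}\bigr).
\]
Use the first bound when $\max|\mu_i|\le(\log T)/4k$ and $|\mu_0|\le\min(\delta_1,\gamma/8)\log T$, and the second bound elsewhere. Since $B\le T^{1/80k}$, the $L^1$-norm of $\widehat{\mathcal G}$ is $\ll T^{-\delta_2}$ for some $\delta_2>0$. By Fourier inversion, $\mathcal G(s,w)\ll T^{-\delta_2}$ for imaginary $(s,w)$.

Let $m$ be the order of vanishing of the fixed function $\mathcal G_0$ at the origin. Put $r=T^{-\delta_2/(m+k)}$. There is an imaginary point $(s,w)$ of size $r$ at which $|\mathcal G_0|\gg r^m$. At that point $|\mathcal A(s)|\gg1$, so $\mathcal L(w+s_i)\ll r$ for some $i$. By \eqref{eq:convex} and Cauchy's estimate, $\mathcal L'\ll T^\eps$ near the origin. Hence $\mathcal L(0)\ll T^\eps r$.
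\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $C$ is large. Put $k_0=n+2+\lceil2/\eta\rceil$ and $\eta'=\gamma_{k_0}/(2k_0^2)$.

Suppose first that every prime dividing $T(\pi)$ is at most $C^{\eta'}$. Discard the primes up to $p_0(k_0)$. The product of the others is at least $C^{\eta/2}$. Multiplying them together one at a time, we find $T\mid T(\pi)$ with
\[
C^{1/(k_0-1)-\eta'}\le T\le C^{1/(k_0-1)} .
\]
For $k=k_0>n+1$, this gives $1\le\Delta\le T^{\gamma_k}$. We are thus in situation (A).

Otherwise, let $T>C^{\eta'}$ be a prime dividing $T(\pi)$, and write $C=T^a$. Then $n\le a\le1/\eta'$. Let $\gamma$ be the minimum of the $\gamma_k$ for $k\le2+1/\eta'$. If $a$ lies within $\gamma$ of an integer, take $k-1$ to be that integer. We are then in situation (A). If not, take $k-1=\lfloor a\rfloor$. We are then in situation (B).

In every case $k>n$ is bounded, and $T$ is at least a fixed power of $C$, both in terms of $n$ and $\eta$. Proposition~\ref{prop:final} completes the proof.
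\end{proof}

\end{document}
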